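# Non-self-dual cuspidal cohomology of congruence subgroups of $SL(n,\mathbb Z)$ for prime $n$

Claude

*Autonomous unpublished manuscript*

The theorems of [HLTT 16] and [Scholze 15] attach a Galois representation to every cuspidal Hecke eigenclass in the cohomology of a congruence subgroup of $SL(n,\mathbb Z)$. What is new in them concerns the classes that are not essentially self-dual, that is, not twists of their own contragredients. It has been an open problem whether, for large $n$, there are any such classes besides those that functoriality produces from smaller groups. In this paper we construct infinitely many for every prime $n\ge 7$.

More precisely, say that a cuspidal automorphic representation $\pi$ of $GL(n)$ has *weight $0$* if $\pi_\infty$ has the infinitesimal character of the trivial representation. Over $\mathbb Q$, these are the representations that contribute to cuspidal cohomology with trivial coefficients [Clozel 90].

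**Theorem 0.1.** *Let $n\ge 7$ be prime. There are infinitely many cuspidal automorphic representations $\pi$ of $GL(n,\mathbb A_{\mathbb Q})$ of weight $0$, no two of them twists of one another, such that the Zariski closure of the image of the $3$-adic Galois representation of $\pi$ contains $SL(n)$. None of them is essentially self-dual.*

The first non-self-dual classes were found by computer, for $n=3$, in [Ash-Grayson-Green 84]; see [Porat 26] for recent computations. Motives of rank $3$ that appear to match such classes were constructed in [van Geemen-Top 94]. One of them is proved automorphic in [Ito-Koshikawa-Mieda 18], and their potential automorphy is proved in [Miagkov 24]. A conditional construction of a Galois representation in rank $4$ appears in [Scholten 99]. For even $n$, automorphic induction from CM fields gives non-self-dual classes, but their Galois representations have small image. To our knowledge, no non-self-dual class was known for any prime $n>3$, and no class with the property in Theorem 0.1 for any $n>3$.

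Our classes come from a family $M_s$ of hypergeometric motives which descends to $\mathbb Q$ although it is not self-dual. Modulo $3$ it agrees with a self-dual family $V_s$, and modulo $n$ the family $V_s$ is induced from a character. Passing automorphy along congruences of this kind goes back to [Darmon 00] and [Harris-Shepherd-Barron-Taylor 10]. Since our congruences hold over $\mathbb Q$, we obtain automorphy over $\mathbb Q$ itself.

The congruence modulo $3$ requires two further results. One is that $M_s$ is potentially diagonalizable at $3$. For crystalline representations with consecutive Hodge–Tate weights and arbitrary ramification, this property is known in dimension $2$ and, for $p\ge5$, in dimension $3$ [Bartlett-Le Hung-Levin 26]. We prove it in every dimension. The other is a lifting theorem without self-duality for $p<n$. The theorems of [ACC+ 23] and [BCGNT 23] assume $p>n$, and we adapt their argument. Our method does not control the level, and it does not treat $n=5$ or composite $n$.

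The paper is arranged as follows. Section 1 recalls the polarizable theory and states the diagonalizability theorem. Sections 2 and 3 construct the two families and study their monodromy and reduction. In section 4 we prove that $V_s$ is automorphic. Section 5 proves the diagonalizability theorem and section 6 the lifting theorem. We deduce Theorem 0.1 in section 7.

## Section 1: Lifting Rings and Polarizable Lifts

Fix an odd prime $p$ and an isomorphism $\overline{\mathbb Q}_p\cong\mathbb C$. Write $r(\pi)$ for the $p$-adic Galois representation of $\pi$, and $\epsilon$ for the cyclotomic character, of Hodge–Tate weight $-1$. A de Rham representation has *weight $0$* if its Hodge–Tate weights at every embedding are $0,1,\dots,n-1$.

We use solvable base change and descent freely, for representations that stay irreducible ([Arthur-Clozel 89], [ACC+ 23, Proposition 6.5.13]). We also use local-global compatibility for conjugate self-dual $\pi$ [BLGGT 14, Theorem 2.1.1].

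**Definition 1.1.** Let $L/\mathbb Q_\ell$ be finite, and let $\rho_1,\rho_2:G_L\to GL(n,\overline{\mathbb Z}_p)$ have the same reduction. We say they *connect*, and write $\rho_1\sim\rho_2$, if they lie on a common geometric irreducible component of the generic fibre of the lifting ring. If $\ell=p$, we require both to be crystalline with the same weights and use the crystalline lifting ring. A representation is *potentially diagonalizable* if its restriction to some open subgroup connects to a sum of crystalline characters.

We need the following facts from [BLGGT 14, §§1.3–1.4].

- The relation $\sim$ is preserved by restriction, duals and twists.
- For $\ell=p$ the generic fibre is smooth, so its components are disjoint. Potential diagonalizability does not depend on the lattice.
- For $\ell\ne p$, call $\rho$ *generic* if $H^0(G_L,\operatorname{ad}\rho(1))=0$. Generic lifts are smooth points, and two generic lifts that connect are isomorphic on inertia.
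- If $\pi$ is regular algebraic, cuspidal and conjugate self-dual, then $r(\pi)$ is generic at every place prime to $p$.

**Lemma 1.2.** *Let $\ell\ne p$. If $\rho_1,\rho_2$ are unipotent on inertia and have conjugate monodromy operators, then they connect after a finite extension of $L$.*

**Proof.** Choose $h\in SL(n,\overline{\mathbb Q}_p)$ such that $\rho_1$ and $\rho_3=h^{-1}\rho_2h$ agree on inertia. Choose $h(z)\in SL(n,\overline{\mathbb Q}_p[z])$ with $h(0)=1$ and $h(1)=h$. Extend $L$ so that $\rho_1$ and $\rho_3$ are very close to $1$.

The tame relation is linear in the image of Frobenius. We may therefore keep the action of inertia and send Frobenius to $(1-z)\rho_1(\mathrm{Fr})+z\rho_3(\mathrm{Fr})$. Conjugating by $h(z)$ gives a representation congruent to $1$ modulo $p$ over a Tate algebra $\mathcal O\langle z\rangle$. This ring is a domain, and the representation specializes to $\rho_1$ and $\rho_2$. ∎

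Let $H\subset GL(n,\overline{\mathbb F}_p)$ be finite, and let $\operatorname{ad}$ be the module of $n\times n$ matrices.

- $H$ is *adequate* if $H^1(H,\overline{\mathbb F}_p)=H^1(H,\operatorname{ad}/\text{scalars})=0$ and the semisimple elements of $H$ span $\operatorname{ad}$ [Thorne 17, Definition 2.20]. This allows $p\mid n$.
- For $p\nmid n$, $H$ is *enormous* if it is irreducible, $H^1(H,\operatorname{ad})=0$, and each simple submodule of $\operatorname{ad}$ contains a nonzero vector fixed by a regular semisimple element of $H$ [ACC+ 23, §6.2]. Enormous groups are adequate.

In the next two theorems, $F$ is an imaginary CM field with $\zeta_p\notin F$, and $\pi$ is a conjugate self-dual cuspidal representation of $GL(n,\mathbb A_F)$ of weight $0$. We assume that $\pi$ is potentially unramified above $p$ and that $\bar r(\pi)(G_{F(\zeta_p)})$ is adequate.

**Theorem 1.3** ([Thorne 12, Theorem 9.1], as extended in [Thorne 17, §7]). *Let $\rho$ be a lift of $\bar r(\pi)$, unramified almost everywhere, with $\rho^c\cong\rho^\vee\epsilon^{1-n}$. If $\rho$ and $r(\pi)$ are ordinary of weight $0$ above $p$, then $\rho$ is automorphic.*

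**Theorem 1.4** ([BLGG 13, Theorem A.4.1]). *Suppose $p\nmid n$ and $r(\pi)$ is potentially diagonalizable above $p$. Let $S$ be a finite set of places of $F^+$, all split in $F$, containing the places above $p$ and those at which $\bar r(\pi)$ ramifies. For $v\in S$ choose $\tilde v\mid v$ and a lift $\rho_v$ of $\bar r(\pi)|_{G_{F_{\tilde v}}}$, which for $v\mid p$ is crystalline of weight $0$ and potentially diagonalizable. Then there is a conjugate self-dual cuspidal $\pi'$ of weight $0$, unramified outside $S$, with $\bar r(\pi')\cong\bar r(\pi)$ and $r(\pi')|_{G_{F_{\tilde v}}}\sim\rho_v$ for all $v\in S$.*

To apply this we need the following result, whose proof is given in section 5.

**Theorem 1.5.** *Let $L/\mathbb Q_p$ be finite. Every potentially crystalline representation of $G_L$ of weight $0$ is potentially diagonalizable.*

## Section 2: Two Hypergeometric Families over $\mathbb Q$

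In sections 2–4 and 7, $n\ge7$ is prime. Let $\omega$ be a primitive cube root of unity, $K=\mathbb Q(\omega)$, and $T$ the norm one torus of $K/\mathbb Q$. Over $K$ it is $\mathbb G_m$, and conjugation acts on the coordinate by $x\mapsto x^{-1}$. In particular $T[3]$ is the *constant* group $\mathbb Z/3$.

**Definition 2.1.** Let $U\subset T$ be the complement of $s^2=-1$, over $\mathbb Z[1/6]$. For $s\in U$ put
$$X_s=\{x\in T^n: x_1\cdots x_n=s^2,\ x_i\ne-1\},\qquad g=s^{-1}\prod_i(1+x_i).$$
The unit $g$ is unchanged when $s$ and all the $x_i$ are inverted, so it is defined over $\mathbb Z[1/6]$. Let $\mathcal L$ be the quadratic local system of the cover $y^2=g$. Let $\mathcal K$ be a cubic local system of the cover $w^3=x_1$, where $w\in T$. Set
$$V_s=H_c^{n-1}(X_{s,\overline{\mathbb Q}},\mathcal L),\qquad M_s=H_c^{n-1}(X_{s,\overline{\mathbb Q}},\mathcal L\otimes\mathcal K).$$

For $s\in U(\mathbb Q)$ these are representations of $G_{\mathbb Q}$. We take $V_s$ with coefficients in $\mathbb Z_p$, for $p$ odd. Unless we say otherwise, $M_s$ has coefficients in $\mathbb Z_3[\omega]$.

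Let $\mathcal L_1$ be the quadratic Kummer sheaf of $1+x$ on $\mathbb G_m$, extended by zero, and let $\mathcal F_k$ be its $k$-fold multiplicative convolution with compact supports. Over $K$, our families are the pullbacks by $t=s^2$ of $\mathcal F_n$ and $(\mathcal L_1\otimes\mathcal K)*\mathcal F_{n-1}$, twisted by the quadratic Kummer sheaf of $s$.

These convolutions are hypergeometric sheaves [Katz 90, §§8.4, 8.17]. With rational coefficients, a $k$-fold one has the following properties.

- It is concentrated in degree $k-1$ and agrees with the convolution without supports.
- Away from $t=(-1)^k$ it is lisse of rank $k$, tame, geometrically irreducible and pure of weight $k-1$.
- At $t=(-1)^k$ it is a middle extension, and the monodromy is a pseudo-reflection of determinant $(-1)^k$.

The exponents at $0$ are $(0,\dots,0)$ for $\mathcal F_k$, and $(0,\dots,0,\pm\frac13)$ for the second convolution. The exponents at $\infty$ are obtained by adding $\frac12$. Each eigenvalue has a single Jordan block.

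**Proposition 2.2.**

1. *$V_s$ and $M_s$ are free of rank $n$, are the fibres of lisse sheaves, and commute with reduction of coefficients. For $p=3$ we have $\overline M_s\cong\overline V_s$.*
2. *$V_s$ is orthogonal with multiplier $\epsilon^{1-n}$, and $M_s^\vee\epsilon^{1-n}\cong M_{1/s}$ rationally.*
3. *$V_s$ and $M_s$ are de Rham of weight $0$.*

**Proof.** (1) We show by induction that $\mathcal F_k$ with $\mathbb F_p$-coefficients is also concentrated in degree $k-1$. Lower degrees vanish by Artin's theorem. For higher degrees we need
$$H^2_c(\mathbb G_m,\mathcal F_{k-1}(x)\otimes\mathcal L_1(t/x))=0.$$
This holds because the monodromy at $x=0$ is $-1$ times a unipotent element. Freeness and compatibility with reduction follow. The reduction has constant rank and, again by Artin's theorem, no punctual sections, so it is lisse. Finally, $\mathcal K$ is trivial modulo $1-\omega$.

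(2) Use Poincaré duality. Inversion carries $X_s$ to $X_{1/s}$, preserves $\mathcal L$, and replaces $\mathcal K$ by its dual.

(3) For both families, and for either sign of $\pm\frac13$, the exponents at $0$ and at $\infty$ lie on disjoint arcs of $\mathbb R/\mathbb Z$. By [Fedorov 18, Theorem 1] the $n$ Hodge indices are then distinct. They lie in $[0,n-1]$, and the de Rham comparison theorem gives the result. ∎

**Lemma 2.3.** *The Zariski closure of the geometric monodromy group of $M$ contains $SL(n)$. For $p=3$, the geometric monodromy group of $\overline V$ contains $\Omega_n(3)$, and the arithmetic monodromy group lies in $O_n(3)$.*

**Proof.** Pullback by $t=s^2$ changes the groups by index at most $2$, so we may work on the $t$-line.

The group for $M$ contains a unipotent element with Jordan blocks of sizes $n-1$ and $1$. It is therefore infinite modulo scalars, and it is primitive because $n$ is prime. By [Beukers-Heckman 89, Theorem 6.5], its Zariski closure contains $SL(n)$ or is orthogonal up to scalars. An orthogonal unipotent element cannot have exactly one block of even size.

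The group for $\overline V$ is generated by $A$ and $B$, where $A$ and $-B$ are unipotent and $\tau=A^{-1}B$ is a reflection, with root $v$ say. On a proper nonzero invariant subspace, or on the quotient by it, $A$ and $B$ would agree. So the group is absolutely irreducible, and $v$ is a cyclic vector for $A$ and for $B$. Thus $A$ and $-B$ each have a single Jordan block. The pairing of Proposition 2.2 is perfect after scaling, and $\bar\epsilon^{1-n}=1$, which gives the last assertion.

Let $R$ be the group generated by the reflections in the roots $A^kv$. We have
$$2(Av,v)/(v,v)=\operatorname{tr}A-\operatorname{tr}B=2n\ne0.$$
So the roots span the space and form a connected system, and $R$ is absolutely irreducible. By the classification in [Zalesskii-Serezhkin 80] and [Wagner 81], either $R\supset\Omega_n(3)$, or $R$ is $W(B_n)$, $W(D_n)$, $S_{n+1}$, $S_{n+2}$ or $W(E_7)$. Note that $A$ and $B$ normalize $R$.

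In the first two of these cases, $A$ permutes $n$ lines. It does so transitively because it is indecomposable. This is impossible, since $A$ has $3$-power order.

In the other three cases $R$ has no outer automorphisms, so the unipotent elements $A$ and $-B$ lie in $R$. Hence $-1=\tau^{-1}A^{-1}(-B)\in R$, which excludes the symmetric groups. In $W(E_7)$ the elements $A$ and $-B$ have order $9$, so they have trace $1$ in the real reflection representation. The displayed identity, computed there, gives $(Av,v)=(v,v)$, hence $Av=v$. Then $R=\langle\tau\rangle$, which is absurd. ∎

**Lemma 2.4.** *Every group $H$ with $\Omega_n(3)\subset H\subset O_n(3)$ is enormous.*

**Proof.** Since $n$ is odd, we may take the form to be $\sum x_i^2$. The reflections in vectors of norm $1$ generate $G=\pm\Omega_n(3)$. Let $N\subset G$ be the group of signed even permutations, and let $\tau$ be the reflection in $w=(1,1,1,1,0,\dots,0)$.

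We claim that $N$ and $\tau$ generate $G$. A vector of norm $1$ has $1,4,7,\dots$ nonzero coordinates. If it has more than one, $N$ moves it to $(1,1,1,-1,\dots)$, and $\tau$ sends this to $(0,0,0,1,\dots)$. So $\langle N,\tau\rangle$ is transitive on vectors of norm $1$, which proves the claim.

Next we show that $H^1(G,\operatorname{ad})=0$. We have $H^1(N,\operatorname{ad})=H^1(A_n,\mathbb F_3^n)=\operatorname{Hom}(A_{n-1},\mathbb F_3)=0$. So a deformation of $G$ over the dual numbers may be taken constant on $N$.

The $-1$-eigenline of the deformed $\tau$ is stable under the involutions $(ij)(56)$, for $i<j\le4$, and under the sign changes of the last $n-4$ coordinates. These involutions fix $w$, so they act trivially on the line. Their common fixed vectors are the multiples of $w$, so the line is undeformed. By duality the fixed hyperplane is undeformed too, and the deformation is trivial. As $[H:\Omega_n(3)]$ is prime to $3$, we get $H^1(H,\operatorname{ad})=0$.

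Since $3\nmid n$, the module $\operatorname{ad}$ is the sum of the scalars, $\Lambda^2$, and the traceless part $S^2_0$ of the symmetric square. The module $\Lambda^2$ is absolutely simple under $N$. Under $N$, the module $S_0^2$ is the sum of its diagonal and off-diagonal parts. These are simple and not isomorphic, and neither is stable under $\tau$. So all three summands are absolutely simple under $G$.

By Zsigmondy's theorem there is a prime modulo which $3$ has order $n-1$. This prime divides $|\Omega_n(3)|$. An element of that order has $n$ distinct eigenvalues, and it has nonzero fixed vectors in all three summands. ∎

## Section 3: Reduction at $3$ and at $n$

**Lemma 3.1.** *There is a finite extension $L_0/\mathbb Q_3$ over which the $3$-adic representations $V_s$ and $M_s$ are crystalline for all $s\equiv1\bmod 3$. If $s\equiv1\bmod n$, then the $n$-adic representation $V_s$ is crystalline at $n$.*

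**Proof.** For a smooth projective variety over a $p$-adic field, the alternating sums of traces of the Weil group on the $p$-adic and $\ell$-adic Weil–Deligne representations agree [Ochiai 99, Theorem D]. By additivity and resolution of singularities, the same holds for compactly supported cohomology of any variety. The representation $V_s$, and the sum of $M_s$ and its conjugate, are integral combinations of the cohomology of $X_s$ and its covers.

It is therefore enough to show that the semisimplified $\ell$-adic representations are unramified over the field in question and pure of weight $n-1$. Purity forces the $p$-adic monodromy operator to vanish. For $V_s$ this is immediate, since $\mathcal F_n$ is lisse over $\mathbb Z[1/2\ell]$ away from $t=-1$.

For $M_s$ we work over $\mathbb Z_3[\omega]$. Up to an unramified twist,
$$M_s=H^1_c(\mathbb G_m,\mathcal G\otimes\mathcal K),\qquad \mathcal G=\mathcal L_1(x)\otimes\mathcal F_{n-1}(s^2/x).$$
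The sheaf $\mathcal G$ is lisse away from the disjoint sections $0,\infty,-1,s^2$ of $\mathbb P^1$, and tame along them. We compute the nearby cycles of $\mathcal G\otimes\mathcal K$, extended by zero to $\mathbb P^1$.

The map $c(w)=w^3$ is finite, and bijective on the special fibre. At a point other than $\pm1$, both $\mathcal G$ and $c^*\mathcal G$ are locally acyclic. So $\mathcal G\to c_*c^*\mathcal G$ is an isomorphism on nearby cycles there. The complementary summand $\mathcal G\otimes\mathcal K$ therefore has none. For the same reason, $\mathcal C\otimes\mathcal K$ has no nearby cycles at a point where $\mathcal C$ is lisse.

Near $-1$, the sheaf $\mathcal G$ is $\mathcal L_1$ tensored with a lisse sheaf of weight $n-2$. By the previous paragraph, the nearby cycles of $\mathcal L_1\otimes\mathcal K$ at $-1$ compute all of $H^1_c(\mathbb G_m,\mathcal L_1\otimes\mathcal K)$. This is an eigenspace in $H^1$ of the elliptic curve $y^2=1+w^3$, which has potentially good reduction. So the contribution at $-1$ has weight $n-1$.

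Along $x=s^2$ the monodromy is a transvection. Near this section, $\mathcal G$ is an extension of $j_!\mathcal Q$ by a lisse sheaf, where $\mathcal Q$ is lisse of rank one. By [Deligne 80, 1.8.4], $\mathcal Q$ has weight $n-1$. The contribution is the fibre of $\mathcal Q\otimes\mathcal K$ at $s^2$, which again has weight $n-1$.

We may take for $L_0$ any field that contains all cubic extensions of $\mathbb Q_3(\omega)$ and over which the elliptic curve has good reduction. ∎

## Section 4: Automorphy of the Self-dual Family

In this section $p=n$. The $n$-torsion in the coefficients lets us compute $\overline V_s$ by Smith theory.

**Lemma 4.1.** *Let $Z_s=\{z\in T:z^n=s\}$. Then $\overline V_s$ is the pushforward from $Z_s$ to $\operatorname{Spec}\mathbb Q$ of the quadratic character of $z+z^{-1}$.*

**Proof.** The group $C=\mathbb Z/n$ permutes the $x_i$ cyclically, and acts on $y^2=g$ fixing $y$. The fixed points in $X_s$ are the points $(z^2,\dots,z^2)$ with $z\in Z_s$, and there $g=(z+z^{-1})^n$.

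On the complement the action is free, so the equivariant cohomology of the complement vanishes in large degrees. Hence, for large $i$, there is a Galois-equivariant isomorphism
$$H^{i-n+1}(C,\overline V_s)\cong H^i(C,H^0(Z_s,\mathcal L))=H^0(Z_s,\mathcal L).$$
The left side is a Galois subquotient of $\overline V_s$, and the right side has dimension $n$. ∎

Let $D_n$ be the dihedral group of order $2n$. Let $H_n=\{\pm1\}\wr D_n$ be the corresponding group of signed permutation matrices.

**Lemma 4.2.** *For $s$ outside a thin subset of $T(\mathbb Q)$ we have $\overline V_s(G_{\mathbb Q(\zeta_n)})=H_n$. This group is adequate.*

**Proof.** Over $\overline{\mathbb Q}(s)$, the $n$ conjugates of $z+z^{-1}$ have disjoint simple zeros. So the geometric monodromy group is $\{\pm1\}\wr\mathbb Z/n$. Since $K\not\subset\mathbb Q(\zeta_n)$, the group $G_{\mathbb Q(\zeta_n)}$ acts on $T[n]$ through $\{\pm1\}$, nontrivially. The first assertion follows by Hilbert irreducibility.

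Put $k=\overline{\mathbb F}_n$. Clearly $H^1(H_n,k)=0$. Taking invariants under the diagonal signs gives $H^1(H_n,\operatorname{ad}/k)=H^1(D_n,k^n/k)$. This group lies between $H^1(D_n,k^n)=H^1(\mathbb Z/2,k)=0$ and $H^2(D_n,k)=0$, so it vanishes.

The diagonal signs span the diagonal matrices. Any two indices $i\ne j$ are exchanged by a reflection of $D_n$. The elements of $H_n$ above that reflection have $2$-power order, and their span contains the matrix unit $E_{ij}$. ∎

**Lemma 4.3.** *If $s\equiv1\bmod n^2$, then $V_s$ is ordinary at $n$.*

**Proof.** The element $s$ has an $n$-th root congruent to $1$ in $T(\mathbb Q_n)$. By Lemma 4.1, inertia acts on $\overline V_s$ as on the permutation module of $\mu_n$. So all its constituents are powers of $\bar\epsilon$.

By Lemma 3.1, $V_s$ is crystalline with weights in $[0,p-1]$. Choose a strongly divisible lattice. In this range the functor of [Fontaine-Laffaille 82] is exact. Over $\overline{\mathbb F}_p$ it sends a simple object of rank $h$, with weights $i_0,\dots,i_{h-1}$, to a fundamental character of level $h$ raised to the power $\sum i_jp^j$. As our weights are distinct, this is a power of $\bar\epsilon$ only if $h=1$.

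So, after an unramified extension, the lattice has a basis $e_i\in\operatorname{Fil}^i$ in which the matrix with columns $p^{-i}\varphi(e_i)$ is triangular modulo $p$, for some ordering of the basis. All principal minors of this matrix are then units.

The reduction of $p^{-j(j-1)/2}\Lambda^j\varphi$ kills every basis vector except $e_0\wedge\dots\wedge e_{j-1}$. Its diagonal entry at that vector is nonzero, so it is not nilpotent. This holds for all $j$, so the Newton and Hodge polygons agree, and $V_s$ is ordinary. ∎

**Theorem 4.4.** *If $s\equiv1\bmod n^2$ and $\overline V_s(G_{\mathbb Q(\zeta_n)})=H_n$, then the compatible system $V_s$ is attached to a self-dual cuspidal representation of $GL(n,\mathbb A_{\mathbb Q})$ of weight $0$.*

**Proof.** All torsion points of $T$, and all points of $Z_s$, are real. So $Z_s=\operatorname{Spec}E$ with $E$ totally real of degree $n$, and $\overline V_s=\operatorname{Ind}\chi$ for a quadratic character $\chi$ of $G_E$.

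Choose a solvable Galois CM field $F$, linearly disjoint from the field cut out by $\overline V_s\oplus\bar\epsilon$. We arrange that its $n$-adic places are split over $F^+$ and split completely in the CM field $F'=FE$.

Take one place from each conjugate pair of $n$-adic places of $F$, and number the places of $F'$ above it $w_0,\dots,w_{n-1}$. By [BLGGT 14, §A.2] there is an algebraic character $\theta$ of $G_{F'}$ with $\theta\theta^c=\epsilon^{1-n}$ and with Hodge–Tate weight $i$ throughout $w_i$. Since $\chi\chi^c=1=\bar\theta\bar\theta^c$, we may multiply $\theta$ by the Teichmüller lift of $\chi\bar\theta^{-1}$ and assume that $\bar\theta=\chi$.

Then $\operatorname{Ind}_{F'}^F\theta$ is a conjugate self-dual lift of $\overline V_s|_{G_F}$. It is potentially crystalline and ordinary of weight $0$. Over the abelian CM extension $F(T[n])$ it stays irreducible, and it is induced from a cyclic extension. So it is automorphic, by cyclic induction and descent.

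By Lemmas 4.2 and 4.3, Theorem 1.3 applies to $V_s|_{G_F}$. Solvable descent finishes the proof. ∎

## Section 5: Proof of Theorem 1.5

We first join the Breuil–Kisin module of $\rho$ to a diagonal one. The use of torus-fixed points and normality for this purpose follows [Kisin 09] and [Bartlett-Le Hung-Levin 26]. The intermediate modules need not be crystalline. We correct this after a base change, using the density of $\overline L$ in $B_{dR}^+$.

We may extend $L$ and the coefficient ring $\mathcal O$ at will. So assume that $\rho$ is crystalline and $\bar\rho$ is trivial. Let $\varpi$ be a uniformizer of $\mathcal O$. Let $W$ be the Witt ring of the residue field of $L$, and let $a$ be a uniformizer of $L$ with Eisenstein polynomial $E(u)$ of degree $e$. Put $\mathfrak S_R=(W\otimes_{\mathbb Z_p}R)[[u]]$ and $N=n(n-1)/2$.

The ring $\mathfrak S_{\mathcal O}$ is a product of copies of $\mathcal O[[u]]$, in each of which $E$ has $e$ distinct roots. Call a matrix over $\mathfrak S_{\mathcal O}$ *regular* if its determinant is $E^N$ times a unit and its elementary divisors at each root $c$ of $E$ are $(u-c)^i$, $0\le i<n$. By [Kisin 06], $\rho$ corresponds to a Breuil–Kisin module whose Frobenius has a regular matrix $A_1$.

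**Step 1. A diagonal matrix with the same reduction.** Since $\bar\rho$ is trivial, the reduction of the module has a saturated $\varphi$-stable flag. So we may assume that $\bar A_1$ is upper triangular. Rescale the basis so that the $(i,j)$ entry is multiplied by $\varpi^{(j-i)/n}$. This only changes the lattice, and it makes $\bar A_1$ diagonal.

In one factor of $\mathfrak S_{\mathcal O}$, let $\nu$ be the vector of $u$-adic valuations of the diagonal entries of $\bar A_1$. The $j\times j$ minors of $A_1$ are divisible by $E^{j(j-1)/2}$. Hence $\nu/e$ lies in the convex hull of the permutations of $(0,\dots,n-1)$.

Replacing $L$ by $L(a^{1/m})$ replaces $A_1(u)$ by $A_1(u^m)$, and multiplies $\nu$ and $e$ by $m$. For suitable $m$ we may thus assume that $\nu$ is a sum of $e$ such permutations. Assigning these to the roots of $E$ gives a regular *diagonal* matrix $A_2$ with $\bar A_2=\bar A_1$.

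**Step 2. A connected family.** Let $\mathcal Y$ parametrize chains of lattices in $\mathfrak S_{\mathcal O}^n$ with one step for each root $c$ and each $1\le j<n$. The quotient at that step is required to be locally free of rank $n-j$ and killed by $u-c$. Thus $\mathcal Y$ is an iterated Grassmann bundle, smooth and projective over $\mathcal O$.

Map a chain to its last lattice. The column spans of $A_1$ and $A_2$ lift to $\mathcal O$-points of $\mathcal Y$. On the special fibre this map is the birational convolution map onto a product of affine Schubert varieties. These are normal [Faltings 03], so the fibres are connected.

The Stein factorization of the map therefore has a single point above the span of $\bar A_1$. Its completed local ring $R$ is a normal domain, flat over $\mathcal O$. The universal lattice over $R$ is spanned by the columns of a matrix $A\in M_n(\mathfrak S_R)$ lifting $\bar A_1$. There are $\mathcal O$-points $y_1,y_2$ of $R$ with $A(y_j)=A_j\gamma_j$ and $\gamma_j\equiv1\bmod\varpi$.

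Adjoin power series variables $X_1,X_2$ to $R$, with $X_i(y_j)=\varpi\delta_{ij}$. Multiply $A$ on the right by $1+\sum X_j(\gamma_j^{-1}-1)/\varpi$. Then $A(y_j)=A_j$.

By construction $\det A$ is $E^N$ times a unit, and the $j\times j$ minors of $A$ are divisible by $E^{j(j-1)/2}$. Apply Gaussian elimination over the semilocal ring at $y_1,y_2$. We find $f\in R$, nonzero at both points, such that $A$ is equivalent to $\operatorname{diag}((u-a)^{i-1})$ over $(L\otimes R[1/pf])[[u-a]]$.

The generic fibre of $\operatorname{Spf}R$ is normal and connected [de Jong 95, §7], and so is its open subset $f\ne0$. That subset is an increasing union of affinoids. So it contains a connected reduced affinoid $\operatorname{Sp}\mathcal A$ through $y_1$ and $y_2$.

**Step 3. Periods.** Write
$$\mathbf B^+=B_{cris}^+\hat\otimes_{\mathbb Q_p}\mathcal A,\qquad \mathbf B=\mathbf B^+[1/t],\qquad \mathbf B_{dR}^+=\varprojlim\,(B_{dR}^+/t^k)\hat\otimes_{\mathbb Q_p}\mathcal A,$$
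and map $u$ to $[a^\flat]$.

There is a matrix $X$ over $A_{\inf}\hat\otimes R$ with $\varphi(X)=XA$ that is invertible over $W(C^\flat)\hat\otimes R$. Indeed, there is a diagonal solution modulo $\mathfrak m_R$. It lifts because $x\mapsto\varphi(x)-x\bar A$ is surjective on vectors over $\mathcal O_{C^\flat}\otimes R/\mathfrak m_R$.

The iteration $Y\mapsto A\varphi(Y)A(0)^{-1}$, started at $1$, converges on the open unit disc to a matrix $Y$ with $YA(0)=A\varphi(Y)$. So $P=XY\in M_n(\mathbf B^+)$ satisfies $\varphi(P)=PA(0)$.

Let $\mathfrak t\in A_{\inf}$ be a solution of $\varphi(\mathfrak t)=pE(0)^{-1}E\,\mathfrak t$ that is nonzero modulo $p$. Put $\lambda=\prod_i\varphi^i(E/E(0))$, so that $\mathfrak t\lambda\in\mathbb Q_p^\times t$. The rank one equations for the determinants show that $\det X$ and $\det Y$ are unit multiples of $\mathfrak t^N$ and $\lambda^N$. So $\det P$ is $t^N$ times a unit.

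Comparing determinants in $P=XA\varphi(Y)A(0)^{-1}$, we see that $X$ and $\varphi(Y)$ are invertible over $\mathbf B_{dR}^+$. Step 2 now gives $g_0,\gamma\in GL(n,\mathbf B_{dR}^+)$ with
$$Pg_0=\gamma\operatorname{diag}(1,t,\dots,t^{n-1}).$$

For invertible $g$, let $\Lambda(g)$ be the lattice of row vectors $x$ with $(xg)_i\in t^{i-1}\mathbf B_{dR}^+$ for all $i$. The rows of $P$ span $\Lambda(g_0)$. If $g$ has entries in $\overline L\otimes\mathcal A$, its columns define a full flag in the $\varphi$-module $D$ with matrix $A(0)$. In that case $\Lambda(g)$ is the lattice of filtered homomorphisms on $D$.

By [Kisin 06, §1.2 and Proposition 2.1.5], the rows of $P(y_1)$ form a basis of $\operatorname{Hom}_{\varphi,\mathrm{Fil}}(D_{y_1},B_{cris})=\rho^\vee$. So they span $\Lambda(g_1)$, where $g_1$ is a basis adapted to the Hodge filtration. The rows of $P(y_2)$ span $\Lambda(g_2)$, where $g_2$ is a permutation matrix at each embedding of $L$.

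**Step 4. Approximation.** The matrix $g_0(y_j)^{-1}g_j$ stabilizes $\Lambda(1)$. Write it as $(1+\nu_j)d_j$, where $d_j$ is diagonal and $\nu_j$ has zero diagonal. Then $\nu_j$ preserves $\Lambda(1)$ and is strictly triangular modulo $t$.

Choose $z_j\in\mathcal A$ with $z_i(y_j)=\delta_{ij}$, and replace $g_0$ by $g_0(1+z_1\nu_1+z_2\nu_2)$. This does not change $\Lambda(g_0)$, and now $g_0(y_j)=g_jd_j^{-1}$.

The field $\overline L$ is dense in $B_{dR}^+/t^n$ [Colmez 12]. Choose a matrix $\tilde g$ over $\overline L\otimes\mathcal A$ close to $g_0$, and algebraic diagonal matrices $d_j'$ close to $d_j^{-1}$. Put
$$g=\tilde g+\sum_j z_j\,(g_jd_j'-\tilde g(y_j)).$$
Then $g$ has entries in $L'\otimes\mathcal A$ for some finite extension $L'/L$. It is as close to $g_0$ modulo $t^n$ as we wish, and at $y_j$ it defines the same flag as $g_j$.

**Step 5. A family of crystalline representations.** Consider the Banach $\mathcal A$-module
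$$\mathcal U=\{x\in t^{-n}(\mathbf B^+)^n:\ \varphi(x)=xA(0),\ x\in(\mathbf B_{dR}^+)^n\},$$
on which $G_L$ acts continuously. Let $\Psi_g:\mathcal U\to\bigoplus_i\mathbf B_{dR}^+/t^{i-1}$ send $x$ to the class of $xg$.

Every $x\in\mathcal U$ is $bP$ with $\varphi(b)=b$. Tensor the fundamental exact sequence
$$0\to\mathbb Q_p\to t^{-k}(B_{cris}^+)^{\varphi=p^k}\to t^{-k}B_{dR}^+/B_{dR}^+\to0$$
with $\mathcal A$. It shows that $\Psi_{g_0}$ is surjective, with kernel free on the rows of $P$. The target is an orthonormalizable $\mathcal A$-module, so $\Psi_{g_0}$ has a continuous section.

For $g$ close to $g_0$, it follows that $\ker\Psi_g$ is free on the rows of a matrix $P_g$ close to $P$. The ratio $\det P_g/\det P$ is fixed by $\varphi$. It has no pole, because the rows of $P_g$ lie in $\Lambda(g)$. So it belongs to $\mathcal A$, and being close to $1$ it is a unit. Thus $P_g\in GL(n,\mathbf B)$, and its rows span $\Lambda(g)$.

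Since $g$ is defined over $L'$, the module $\ker\Psi_g$ is a continuous representation of $G_{L'}$ over $\mathcal A$. By the previous paragraph, its fibre at each point $y$ is crystalline. That fibre is $\operatorname{Hom}_{\varphi,\mathrm{Fil}}(D_y,B_{cris})$ for the flag $g(y)$. At $y_1$ it is $\rho^\vee|_{G_{L'}}$, and at $y_2$ it is a sum of characters.

Enlarge $L'$ so that the family is trivial modulo $p$. We obtain a map from the connected space $\operatorname{Sp}\mathcal A$ to the generic fibre of a crystalline lifting ring. Hence the fibres at $y_1$ and $y_2$ connect, and Theorem 1.5 is proved. ∎

## Section 6: A Lifting Theorem without Self-duality

Recall that $\bar\rho$ is *decomposed generic* if there is a prime $\ell\ne p$, split completely in $F$, with the following property: at every place above $\ell$, $\bar\rho$ is unramified and no two Frobenius eigenvalues have ratio $\ell$.

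**Theorem 6.1.** *Let $p\nmid 2n$. Let $F$ be a Galois CM field with $\zeta_p\notin F$, containing an imaginary quadratic field $F_0$ in which $p$ splits. Suppose that $F^+$ has at least five places above $p$. Let $\rho:G_F\to GL(n,\overline{\mathbb Z}_p)$ be unramified almost everywhere. Assume:*

1. *$\bar\rho$ is decomposed generic, and $\bar\rho(G_{F(\zeta_p)})$ is enormous.*
2. *There is a conjugate self-dual cuspidal $\pi$ of weight $0$, unramified above $p$, with $\bar r(\pi)\cong\bar\rho$ and $\rho|_{G_{F_v}}\sim r(\pi)|_{G_{F_v}}$ for every finite $v$.*

*Then $\rho$ is attached to a cuspidal representation of $GL(n,\mathbb A_F)$ of weight $0$.*

**Proof.** We use the patching method of [Calegari-Geraghty 18] in the form given in [ACC+ 23]. Take the coefficient ring $\mathcal O$ large, with residue field $k$. Put $d=[F^+:\mathbb Q]$ and $l_0=nd-1$.

Choose a neat level $J=\prod J_v$, hyperspecial above $p$, with $\pi^J\ne0$. Let $S$ consist of all places above a finite set of rational primes. We take this set to include $p$, the primes that ramify in $F$ or for $\rho$, and the primes at which $J$ is not hyperspecial.

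Let $\mathfrak m$ be the maximal ideal of the Hecke algebra belonging to $\bar\rho$, and let $C_0$ be the dual of $R\Gamma(X_J,\mathcal O)_{\mathfrak m}$. By [ACC+ 23, Theorem 2.4.10], the cohomology of $C_0[1/p]$ lies in $l_0+1$ consecutive degrees. Its eigensystems are those of cuspidal representations of weight $0$, and they include that of $\pi$.

For $v\mid p$, let $R_v$ be the crystalline lifting ring of weight $0$. For the other $v\in S$, let $R_v$ be the full lifting ring. Put $R^{loc}=\hat\otimes_{v\in S} R_v$. By [Kisin 08] and [Shotton 18, Theorem 2.5],
$$\dim R^{loc}=1+n^2|S|+n(n-1)d.$$
Let $R$ be the corresponding global deformation ring. Patching requires three inputs.

*(a) Taylor–Wiles primes.* By hypothesis (1) and [ACC+ 23, §6.2], there is an integer $q$ and, for each $m$, a set $Q_m$ of $q$ places with the following properties. Each has norm $\equiv1\bmod p^m$, residue characteristic split in $F_0$, and distinct Frobenius eigenvalues on $\bar\rho$. Moreover, the $S$-framed deformation ring allowing ramification at $Q_m$ is a quotient of
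$$R_\infty=R^{loc}[[X_1,\dots,X_{qn-n^2d}]].$$

*(b) Galois representations.* Let $J_0(Q_m)$ be the Iwahori level at $Q_m$. Let $J_1(Q_m)$ be its usual normal subgroup with $p$-group quotient $\Delta_m$. An ordering of the Frobenius eigenvalues gives a maximal ideal $\mathfrak n$ of the algebra of Bernstein operators at $Q_m$.

The Hecke algebra of $R\Gamma(X_{J_1(Q_m)},\mathcal O)_{\mathfrak m,\mathfrak n}$ carries a deformation of $\bar\rho$, modulo an ideal whose nilpotence degree is independent of $m$. By [ACC+ 23, Theorem 3.1.1], its characteristic polynomials at $Q_m$ are given by the Bernstein operators. So, by Hensel's lemma, its inertial characters there are the diamond operators. By [Caraiani-Newton 23, Theorem 1.3], it factors through $R_v$ at each $v\mid p$. Our assumptions on $F$, $S$ and $\bar\rho$ give the hypotheses of these two theorems, which allow small $p$.

*(c) Comparison of levels.* We claim that restriction followed by projection is an isomorphism
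$$R\Gamma(X_J,\mathcal O)_{\mathfrak m}\longrightarrow R\Gamma(X_{J_0(Q_m)},\mathcal O)_{\mathfrak m,\mathfrak n}.$$
The usual proof divides by $n!$, so we give another. It suffices to treat one place $v$ at a time, with coefficients in $k$.

The Iwahori–Hecke algebra over $k$ is $k[\mathbb Z^n\rtimes S_n]$, and $\mathrm{res}\circ\mathrm{cores}=\sum_{w\in S_n}w$. For $b\in k[\mathbb Z^n]$ we have
$$\Big(\sum w\Big)\,b\,\Big(\sum w\Big)=\Big(\sum w(b)\Big)\Big(\sum w\Big).$$
So $\mathrm{cores}\circ b\circ\mathrm{res}$ is the spherical operator with Satake transform $\sum_w w(b)$.

The ideals $w\mathfrak n$ are distinct. We can therefore choose $b$ so that it acts as the projector $e$ onto the $\mathfrak n$-part, is $1$ modulo $\mathfrak n$, and lies in $w\mathfrak n$ for all $w\ne1$. Then $\sum w(b)$ is a unit at $\mathfrak m$, so $e\circ\mathrm{res}$ is injective. Also $e\circ\mathrm{res}\circ\mathrm{cores}\circ e=\sum_w ewe=e$, so it is surjective.

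We now apply the formal construction of [ACC+ 23, §6.4]. It produces:

- a power series ring $S_\infty$ over $\mathcal O$ of dimension $qn+n^2|S|$, with augmentation ideal $\mathfrak a$;
- a perfect complex $C_\infty$ over $S_\infty$ with $C_\infty\otimes^{\mathbf L}S_\infty/\mathfrak a\cong C_0$;
- a finite $S_\infty$-algebra $\mathbb T_\infty$ of endomorphisms of $C_\infty$ which, modulo a nilpotent ideal, is a quotient of the $S_\infty$-algebra $R_\infty$;
- a surjection $R_\infty/\mathfrak a\to R$, compatible modulo nilpotents with the Hecke action on $C_0$.

Our counts give $\dim R_\infty=\dim S_\infty-l_0$.

Let $x,y\in\operatorname{Spec}R_\infty$ be the points defined by $r(\pi)$ and $\rho$. Both lie above $\mathfrak a$, and $x\in\operatorname{Spec}\mathbb T_\infty$. The complex $C_{\infty,\mathfrak a}$ has a free model in $l_0+1$ consecutive degrees, and its cohomology has codimension at least $l_0$. By [Calegari-Geraghty 18, Lemma 6.2], that cohomology is a single Cohen–Macaulay module $\mathcal M$, in the top degree and of codimension exactly $l_0$. Hence $\operatorname{Spec}\mathbb T_\infty$ contains an irreducible component of $\operatorname{Spec}R_\infty$ through $x$.

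The point $x$ is regular, by the facts recalled after Definition 1.1. So there is only one such component, and hypothesis (2) puts $y$ on it. By Nakayama's lemma, $y$ is in the support of $\mathcal M/\mathfrak a\mathcal M$, which is the top cohomology of $C_0[1/p]$. So $\rho$ is automorphic. ∎

## Section 7: Non-self-dual Cuspidal Classes

Now let $p=3$, and let $L_0$ be as in Lemma 3.1.

**Lemma 7.1.** *If $s$ is close enough to $1$ in $T(\mathbb Q_3)$ and $\overline M_s$ is absolutely irreducible, then $M_s|_{G_{L_0}}\sim(M_s^\vee\epsilon^{1-n})|_{G_{L_0}}$.*

**Proof.** The sheaf $M/3^j$ is finite étale. So for $s$ close to $1$, its fibres at $s$ and $1$ are isomorphic $G_{\mathbb Q_3}$-modules. The generic fibre of the crystalline lifting ring of $\overline M_1|_{G_{L_0}}$ has finitely many components, and they are disjoint. Thus every crystalline lift close enough to $M_1$ connects to it.

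Hence $M_s\sim M_1\sim M_{1/s}$ over $L_0$. Finally, $M_{1/s}\cong M_s^\vee\epsilon^{1-n}$ by Proposition 2.2. This holds integrally, since the reduction is irreducible. ∎

**Theorem 7.2.** *Let $s\in T(\mathbb Q)$ satisfy the hypotheses of Theorem 4.4 and Lemma 7.1, and suppose that $\overline M_s(G_{\mathbb Q})\supset\Omega_n(3)$. Then $M_s$ is attached to a cuspidal representation of $GL(n,\mathbb A_{\mathbb Q})$ of weight $0$.*

**Proof.** Let $S_0$ consist of $3$ and the primes at which $M_s$ ramifies. Fix a prime $\ell_0\equiv2\bmod 3$ outside $S_0$. Fix an imaginary quadratic field $F_0$ in which $\ell_0$ and all the primes of $S_0$ split.

We use fields $F=F_0F^+$, where $F^+$ is totally real, Galois and solvable over $\mathbb Q$, and split completely at $\ell_0$. By class field theory we can make the completions at $S_0$ as large as we please, and make the number of $3$-adic places at least five.

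For any such field we have $\zeta_3\notin F$. Since $\Omega_n(3)$ is perfect, it is contained in $\overline M_s(G_{F(\zeta_3)})$, and this group is enormous by Lemma 2.4. A prime that splits in $F(\zeta_3)$ and has regular semisimple Frobenius shows that $\overline M_s|_{G_F}$ is decomposed generic.

Choose such an $F$ whose $3$-adic completions contain $L_0$, and over which $M_s$ is unipotent on inertia away from $3$. By Theorem 4.4, the representation $\overline M_s=\overline V_s$ has the conjugate self-dual automorphic lift $V_s|_{G_F}$. By Lemma 3.1 and Theorem 1.5, both $V_s$ and $M_s$ are potentially diagonalizable above $3$.

Apply Theorem 1.4 to the places above $S_0$, with the following lifts.

- For $v\mid3$, take $\rho_v=M_s|_{G_{F_{\tilde v}}}$.
- For $v\nmid3$, take a generic lift that agrees with $M_s$ on inertia. One exists because the possible images of Frobenius form an open subset of a linear space, in which the generic ones are Zariski open and nonempty.

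We obtain a conjugate self-dual $\pi'$, and we compare $r(\pi')$ with $M_s$. Since $M_s$ is a representation of $G_{\mathbb Q}$, complex conjugation identifies its restrictions at $\tilde v$ and $\tilde v^c$. It identifies the restriction of $r(\pi')$ at $\tilde v^c$ with that of $r(\pi')^\vee\epsilon^{1-n}$ at $\tilde v$.

For $v\mid3$, the two representations connect at $\tilde v$ by construction, and hence at $\tilde v^c$ by Lemma 7.1. For $v\nmid3$, they are isomorphic on inertia at $\tilde v$, because $r(\pi')$ and $\rho_v$ are generic. A nilpotent operator is conjugate to its dual, so the same holds at $\tilde v^c$. By Lemma 1.2 they connect at these places after we enlarge $F$. Outside $S_0$ both are unramified, so they connect there as well.

Theorem 6.1 now shows that $M_s|_{G_F}$ is automorphic of weight $0$. It is irreducible, and solvable descent finishes the proof. ∎

**Proof of Theorem 0.1.** Fix a number field $N$. By Lemmas 2.3 and 4.2 and Hilbert irreducibility, all $s\in T(\mathbb Q)$ outside a thin set have the following three properties. For the first, we use the version for $p$-adic Lie groups in [Serre 89, §10.6].

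- The Zariski closure of $M_s(G_{\mathbb Q})$ contains $SL(n)$.
- $\overline M_s(G_N)\supset\Omega_n(3)$.
- The image of $G_{\mathbb Q(\zeta_n)}$ on $V_s$ modulo $n$ is $H_n$.

The curve $T$ is rational, so the complement of a thin set is dense in $T(\mathbb Q_3)\times T(\mathbb Q_n)$ [Serre 92, §3.5]. We may therefore take $s$ close to $1$ at both places. Theorem 7.2 then gives a cuspidal $\pi_s$ of weight $0$ with $r(\pi_s)\cong M_s$.

The standard representation of $SL(n)$ is not self-dual. So $M_s$ is not a twist of its dual, and $\pi_s$ is not essentially self-dual.

Finally, suppose that $s_1,\dots,s_k$ have been chosen. Take for $N$ the field cut out by $\overline M_{s_1},\dots,\overline M_{s_k}$. The next representation $\overline M_s$ has nontrivial projective image on $G_N$. So $\pi_s$ is not a twist of any $\pi_{s_i}$, and Theorem 0.1 is proved. ∎

## References

[ACC+ 23] Allen, P., Calegari, F., Caraiani, A., Gee, T., Helm, D., Le Hung, B., Newton, J., Scholze, P., Taylor, R. and Thorne, J., Potential automorphy over CM fields, Ann. of Math. 197 (2023).

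[Arthur-Clozel 89] Arthur, J. and Clozel, L., Simple algebras, base change, and the advanced theory of the trace formula, Ann. of Math. Studies 120, 1989.

[Ash-Grayson-Green 84] Ash, A., Grayson, D. and Green, P., Computations of cuspidal cohomology of congruence subgroups of $SL(3,\mathbb Z)$, J. Number Theory 19 (1984).

[Bartlett-Le Hung-Levin 26] Bartlett, R., Le Hung, B. and Levin, B., Resolutions of spaces of crystalline representations and modularity, arXiv:2604.17466.

[BCGNT 23] Boxer, G., Calegari, F., Gee, T., Newton, J. and Thorne, J., The Ramanujan and Sato–Tate conjectures for Bianchi modular forms, arXiv:2309.15880.

[Beukers-Heckman 89] Beukers, F. and Heckman, G., Monodromy for the hypergeometric function ${}_nF_{n-1}$, Invent. Math. 95 (1989).

[BLGG 13] Barnet-Lamb, T., Gee, T. and Geraghty, D., Serre weights for rank two unitary groups, Math. Ann. 356 (2013).

[BLGGT 14] Barnet-Lamb, T., Gee, T., Geraghty, D. and Taylor, R., Potential automorphy and change of weight, Ann. of Math. 179 (2014).

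[Calegari-Geraghty 18] Calegari, F. and Geraghty, D., Modularity lifting beyond the Taylor–Wiles method, Invent. Math. 211 (2018).

[Caraiani-Newton 23] Caraiani, A. and Newton, J., On the modularity of elliptic curves over imaginary quadratic fields, arXiv:2301.10509.

[Clozel 90] Clozel, L., Motifs et formes automorphes, in Automorphic Forms, Shimura Varieties and L-functions I, Academic Press, 1990.

[Colmez 12] Colmez, P., Une construction de $B_{dR}^+$, Rend. Semin. Mat. Univ. Padova 128 (2012).

[Darmon 00] Darmon, H., Rigid local systems, Hilbert modular forms, and Fermat's last theorem, Duke Math. J. 102 (2000).

[Deligne 80] Deligne, P., La conjecture de Weil II, Publ. Math. IHÉS 52 (1980).

[Faltings 03] Faltings, G., Algebraic loop groups and moduli spaces of bundles, J. Eur. Math. Soc. 5 (2003).

[Fedorov 18] Fedorov, R., Variations of Hodge structures for hypergeometric differential operators and parabolic Higgs bundles, Int. Math. Res. Not. (2018).

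[Fontaine-Laffaille 82] Fontaine, J.-M. and Laffaille, G., Construction de représentations $p$-adiques, Ann. Sci. École Norm. Sup. 15 (1982).

[van Geemen-Top 94] van Geemen, B. and Top, J., A non-selfdual automorphic representation of $GL_3$ and a Galois representation, Invent. Math. 117 (1994).

[Harris-Shepherd-Barron-Taylor 10] Harris, M., Shepherd-Barron, N. and Taylor, R., A family of Calabi–Yau varieties and potential automorphy, Ann. of Math. 171 (2010).

[HLTT 16] Harris, M., Lan, K.-W., Taylor, R. and Thorne, J., On the rigid cohomology of certain Shimura varieties, Res. Math. Sci. 3 (2016).

[Ito-Koshikawa-Mieda 18] Ito, T., Koshikawa, T. and Mieda, Y., Galois representations associated with a non-selfdual automorphic representation of $GL(3)$, arXiv:1811.11544.

[de Jong 95] de Jong, A. J., Crystalline Dieudonné module theory via formal and rigid geometry, Publ. Math. IHÉS 82 (1995).

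[Katz 90] Katz, N., Exponential sums and differential equations, Ann. of Math. Studies 124, 1990.

[Kisin 06] Kisin, M., Crystalline representations and $F$-crystals, in Algebraic Geometry and Number Theory, Progr. Math. 253, 2006.

[Kisin 08] Kisin, M., Potentially semi-stable deformation rings, J. Amer. Math. Soc. 21 (2008).

[Kisin 09] Kisin, M., Moduli of finite flat group schemes, and modularity, Ann. of Math. 170 (2009).

[Miagkov 24] Miagkov, K., Potential automorphy of certain non self-dual 3-dimensional Galois representations, arXiv:2405.02970.

[Ochiai 99] Ochiai, T., $\ell$-independence of the trace of monodromy, Math. Ann. 315 (1999).

[Porat 26] Porat, Z., On the cuspidal cohomology of Iwahori congruence subgroups of $SL(3,\mathbb Z)$, arXiv:2609.01776.

[Scholten 99] Scholten, J., A non-selfdual 4-dimensional Galois representation, arXiv:math/9905219.

[Scholze 15] Scholze, P., On torsion in the cohomology of locally symmetric varieties, Ann. of Math. 182 (2015).

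[Serre 89] Serre, J.-P., Lectures on the Mordell–Weil theorem, Vieweg, 1989.

[Serre 92] Serre, J.-P., Topics in Galois theory, Jones and Bartlett, 1992.

[Shotton 18] Shotton, J., The Breuil–Mézard conjecture when $l\ne p$, Duke Math. J. 167 (2018).

[Thorne 12] Thorne, J., On the automorphy of $l$-adic Galois representations with small residual image, J. Inst. Math. Jussieu 11 (2012).

[Thorne 17] Thorne, J., A 2-adic automorphy lifting theorem for unitary groups over CM fields, Math. Z. 285 (2017).

[Wagner 81] Wagner, A., Determination of the finite primitive reflection groups over an arbitrary field of characteristic not two, I–III, Geom. Dedicata 9 (1980) and 10 (1981).

[Zalesskii-Serezhkin 80] Zalesskii, A. E. and Serezhkin, V. N., Finite linear groups generated by reflections, Izv. Akad. Nauk SSSR Ser. Mat. 44 (1980).
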